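\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Cor]{Definition}

\def\C{{\mathbb C}} \def\P{{\mathbb P}} \def\e{\varepsilon}
\def\cL{{\mathcal L}} \def\cN{{\mathcal N}} \def\cO{{\mathcal O}}
\def\cC{{\mathcal C}} \def\cE{{\mathcal E}} \def\cV{{\mathcal V}}
\def\fm{{\mathfrak m}} \def\one{{\mathbf 1}}
\def\tL{\widetilde{\mathcal L}} \def\tW{\widetilde W}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\CC}{CC}

\begin{document}

\title{Sharp bounds for non-isolated Noetherian intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer the following question: \emph{how many isolated solutions can
be born from a possibly non-isolated zero of a system of Noetherian
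functions?} Let $k$ commuting polynomial vector fields of degree at most
$\delta$ in $\C^n$ be independent at $p$, and let $\cL$ be the leaf through
$p$. We show that polynomials of degrees $d_1,\dots,d_k$ have at most
$K_{n,k}\,d_1\cdots d_k\max(d_1,\dots,d_k,\delta)^{n-k}$ isolated common
zeros in a neighborhood of $p$ in $\cL$ that does not depend on their
coefficients. The constant is explicit, and the dependence on all the
degrees is optimal. For an arbitrary Noetherian chain we prove the
Gabrielov--Khovanskii conjecture with the exact exponent, which is the
transcendence degree of the chain.
\end{abstract}
\maketitle

\section{Introduction}

Consider $k$ commuting polynomial vector fields of degree at most $\delta$
on $\C^n$, a point $p$ where they are independent, and the leaf $\cL$
through $p$. Polynomials restricted to $\cL$ are known as
\emph{Noetherian functions}. A system of $k$ such functions may vanish on
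a set of positive dimension through $p$, and a small change of its
coefficients may then create a cluster of isolated solutions near $p$. We
are concerned with the following question: \emph{how large can this
cluster be, in terms of the degrees?}

For Pfaffian functions, whose differential equations are triangular,
Khovanskii's theory of fewnomials \cite{Kho} gives global bounds over the
reals. Gabrielov \cite{Gab1} bounded the size of such clusters in the
complex domain; see also \cite{B2}. Both arguments remove the equations of
the chain one at a time by a form of the Rolle lemma, and this requires
triangularity.

Khovanskii conjectured that an effective local bound exists for all
Noetherian functions. In the form due to Gabrielov and Khovanskii
\cite{GK} (see \cite[Conjecture~1]{B3}), the leaf is fixed and the
coefficients of $k$ polynomials of degree $d$ depend analytically on a
parameter. One is to bound the number of isolated solutions that converge
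to $p$. For $k=1$ the problem reduces to bounding an order of vanishing,
and the optimal growth $d^n$ is known \cite{Nes,Gab2,B1}. For any $k$,
Gabrielov and Khovanskii obtained a bound of order $d^{2n}$ when the
limiting solution is isolated.

Much weaker estimates are known in the non-isolated case. For $k=2$,
Binyamini and Novikov \cite{BN1} gave an effective procedure that bounds
the intersection multiplicity left after the common branches of two
functions are removed. In \cite{BN2} they treated all $k$, assuming that
the dependence on the parameter is itself Noetherian, and obtained the
bound $(n\max(d,\delta))^{16n^{20k+3}}$. Binyamini \cite{B3} then proved
the conjecture in general, with a primitive recursive bound. To our
knowledge, no bound polynomial in $d$ was known in the conjecture for
$k\ge2$.

In this paper we determine the order of growth. For equations of degrees
$d_1,\dots,d_k$ and any deformation, the cluster has at most
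\begin{equation}\label{eq:intro}
 K_{n,k}\,d_1\cdots d_k\max(d_1,\dots,d_k,\delta)^{n-k},
 \qquad K_{n,k}=(n+1)^{(k+4)^2(n+1)},
\end{equation}
points (Theorem~\ref{thm:main}). The same number bounds the multiplicities
of \cite{BN1,BN2}, and it improves the exponent of \cite{GK} for isolated
zeros. For all values of the degrees, \eqref{eq:intro} is attained up to a
factor depending only on the dimensions. We also treat Noetherian chains
whose vector fields do not commute away from $\cL$. For every chain, the
maximal cluster for equations of degree $d$ has order exactly $d^\kappa$,
where $\kappa$ is the dimension of the Zariski closure of $\cL$.

The proof starts from the idea, due to Gabrielov \cite{Gab2} and
Gabrielov--Khovanskii \cite{GK}, of writing an isolated multiplicity as an
integral with respect to the Euler characteristic. As in \cite{B1}, we
evaluate such integrals through polar varieties. We make the zero isolated
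by adding terms of very high degree, in the manner of the L\^e--Iomdine
formulas \cite{Mas} and of the theory of Segre numbers \cite{GG}. There are
two new steps. First, the added terms cost nothing if one computes
\emph{modulo} a large integer $j$ that appears in their exponents. Second,
the resulting bound is linear in the degree in the deformation parameter,
so a ramified change of the parameter removes that degree altogether.

The leaf is fixed throughout, and our neighborhood of $p$ depends on the
degrees. We prove nothing about solutions on a varying leaf, or on a
prescribed compact set as in \cite[Conjecture~2]{B3}. For chains that do
not commute away from $\cL$, we do not claim optimality in $\delta$.

\section{Setup and notation}\label{sec:setup}

Let $V_1,\dots,V_k$ be polynomial vector fields on $X=\C^n$ of degree at
most $\delta$, where $\delta\ge1$, which are independent at $p=0$. Let
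$W\ni p$ be an algebraic set that is invariant under their flows and on
which all the brackets $[V_i,V_l]$ vanish. The main case is $W=X$. The
flows commute on $W$. So near $p$ the set $W$ is a product $\cL\times S$,
where $\cL$ is the leaf through $p$ and $S$ is an analytic germ, and
$V_i=\partial/\partial t_i$ for suitable coordinates $t$ on $\cL$.

This covers all Noetherian chains in the sense of \cite{GK}, where the
fields are only known to commute along one integral manifold $\cL$. One may
take for $W$ the Zariski closure of $\cL$. One may also take the union of
all the integral manifolds. By \cite[Theorem~4]{GK}, this union is cut out
by polynomials of degree at most $(2\delta(n+2))^{2n+1}$.

\begin{Def}
For $d_1,\dots,d_k\ge1$, let $\cN(d_1,\dots,d_k)$ be the least $M$ with the
following property. There is a neighborhood of $p$ in $\cL$ in which every
system $F_1=\dots=F_k=0$ with $\deg F_i\le d_i$ has at most $M$ isolated
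solutions, counted with multiplicities.
\end{Def}

Clearly $\cN$ bounds the number of isolated solutions that converge to $p$
in any family of such systems.

We adjoin a coordinate $\e$ and put
\[
 \nu=n+1,\qquad r=k+1,\qquad Q=\nu^r,\qquad q=Q+1 .
\]
The coordinates on $\C^\nu=X\times\C$ are $x=(x_1,\dots,x_\nu)$, with
$x_\nu=\e$. We set $V_r=\partial/\partial\e$, $\tW=W\times\C$ and
$\tL=\cL\times\C$.

Let $J=\C^\nu\times\C^R$, with coordinates $(x,u)$, be the space of
$q$-jets of maps $h\colon\C^\nu\to\C^r$. We write $\jet h(x)\in\C^R$ for
the list of all derivatives of $h$ of order at most $q$. A \emph{section}
is any holomorphic map $\sigma\colon\C^\nu\to\C^R$, not necessarily of the
form $\jet h$. A \emph{cycle} in $J$ is an effective analytic cycle of pure
dimension $R$, defined at least near the origin. We denote by
$(C\cdot\sigma)_x$ the multiplicity of an isolated intersection of a cycle
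$C$ with the graph of $\sigma$ over $x$. We freely use conservation of
number and the compatibility of proper intersections with pull-back
\cite{Ful}.

The word \emph{generic} means outside a set of measure zero, which may
depend on all the earlier choices. Euler integrals are taken with respect
to the compactly supported Euler characteristic.

\section{Perturbations and congruences}

In this section we introduce the perturbations and compute their effect
modulo $j$. Let $a$ run over the triples $(i,\gamma,l)$ with
$1\le i\le\nu$, $1\le l\le r$, and $\gamma$ a multi-index with
$q\le|\gamma|\le2q$. Let $N$ be the number of triples, write $i(a)=i$, and
put $b_a=x_i^qx^\gamma\mathbf e_l$, where $\mathbf e_l$ is the $l$-th basis
vector of $\C^r$.

\begin{Def}
For an integer $j\ge1$ and $c\in\C^N$, put
\begin{gather*}
 b_c=\sum_a c_ab_a,\qquad h_c=\sum_a c_a\,x_{i(a)}^j\,b_a,\\
 \tau_a=x_{i(a)}^{-j}\jet\big(x_{i(a)}^jb_a\big),\qquad
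 \tau_c=\sum_a c_a\tau_a .
\end{gather*}
\end{Def}

The sections $\tau_a$ are polynomial, of degree at most $3q$ \emph{whatever
the value of $j$}, and the component of order zero of $\tau_a$ is $b_a$.
Where $x_i\ne0$, the vectors $\tau_a(x)$ with $i(a)=i$ span $\C^R$.

The plan is to compute the multiplicity of a system perturbed by $h_c$ in
two ways. On the leaf, it is congruent modulo $j$ to a number that measures
the original non-isolated zero. In the ambient space, it is congruent to a
number controlled by the Bezout theorem. For large $j$ the two numbers must
be equal.

\subsection{Local degrees}

Let $(Z,0)$ be an irreducible analytic germ of dimension $N$, and let
$f\colon(Z,0)\to(\C^N,0)$ be holomorphic. For generic $c\in\C^N$, let
$e(f)$ be the number of solutions of $f=\eta c$ that tend to $0$ as
$\eta\to0$. If $f$ is finite, this is its degree. If $f\equiv0$, it is
zero.

Suppose $f\not\equiv0$. Take a resolution $Y\to Z$ on which the components
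of $f$ generate an invertible ideal, so that $f$ defines a morphism
$[f]\colon Y\to\P^{N-1}$. Then
\begin{equation}\label{eq:e}
 e(f)=\sum_E\ord_Ef\cdot\deg\big([f]|_E\big),
\end{equation}
where $E$ runs over the prime divisors of $Y$ lying over $0$. Indeed, the
fiber of $Y$ over $0$ is compact, of dimension at most $N-1$. So
$[f]^{-1}([c])$ meets this fiber only at general points of the divisors
$E$, transversally, and there are $\deg([f]|_E)$ such points on $E$. Near
each of them $[f]^{-1}([c])$ is a disc on which $f=t^{\ord_Ef}c$. This also
shows that the solutions counted by $e(f)$ are simple.

\begin{Lem}\label{lem:degree}
Let $Z\subset\C^\nu_x\times\C^N_w$, and let $\lambda\colon Z\to\C^N$ be
holomorphic. Suppose that on $Z$
\[
 |\lambda|=O(|x|^j),\qquad |x|^j=O(|w-\lambda|).
\]
Then $w-\lambda$ is finite, and $e(w-\lambda)\equiv e'\pmod j$ for some
$e'$ with $0\le e'\le e(w)$. If $j>e(w)$, one can take $e'=e(w)$.
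\end{Lem}
\begin{proof}
Put $f=w-\lambda$. The hypotheses give $|f|\asymp\max(|w|,|x|^j)$. So $f$
is finite, and on a common resolution
$\ord_Ef=\min(\ord_Ew,\,j\ord_Ex)$, where a zero map has order $\infty$.

If $\ord_Ew\ge j\ord_Ex$, the term of $E$ in \eqref{eq:e} is divisible by
$j$. Otherwise $\ord_Ef=\ord_Ew$ and $[f]=[w]$ on $E$, so the term of $E$
is the same for $f$ and for $w$. Let $e'$ be the sum of the terms of the
second kind. If $j>e(w)$, every $E$ that contributes to $e(w)$ has
$\ord_Ew\le e(w)<j\ord_Ex$, so it is of the second kind.
\end{proof}

\subsection{Cycles in the jet space}

For a cycle $C$ in $J$ and generic $c$, let $e_j(C)$ be the total
multiplicity of those intersections of $C$ with the graph of $\eta\tau_c$
that tend to the origin as $\eta\to0$. The next proof shows that these
intersections are isolated.

\begin{Lem}\label{lem:congruence}
For generic $c$, the graph of $\jet h_c$ meets $C$ near the origin at most
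in the origin, and
\[
 (C\cdot\jet h_c)_0\equiv e'\pmod j,\qquad 0\le e'\le e_j(C).
\]
If $j>e_j(C)$, one can take $e'=e_j(C)$.
\end{Lem}
\begin{proof}
Define $\Theta\colon\C^\nu\times\C^N\to J$ by
$\Theta(x,w)=(x,\sum w_a\tau_a(x))$. This is a submersion for $x\neq0$, and
$\{x=0\}$ has codimension $\nu$. Hence $C'=\Theta^*C$ is an effective cycle
of pure dimension $N$. The map $\Theta$ takes the graph $w=\eta c$ to the
graph of $\eta\tau_c$. It takes the graph $w=\lambda(x)$, where
$\lambda_a=c_ax_{i(a)}^j$, to the graph of $\jet h_c$. So $e_j(C)$ is the
sum of the numbers $e(w)$ over the components of $C'$ at the origin, with
their multiplicities. When $w-\lambda$ is finite on $C'$, the number
$(C\cdot\jet h_c)_0$ is the corresponding sum of the $e(w-\lambda)$. By
Lemma~\ref{lem:degree}, it is enough to prove that for generic $c$
\begin{equation}\label{eq:nondeg}
 |x|^j=O(|w-\lambda|)\quad\text{on }C'.
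\end{equation}

Consider the chart $x_1=y_1$, $x_i=y_1y_i$ $(i>1)$ of the blow-up of the
origin of $\C^\nu$. The other charts are treated in the same way. Write
$\jet_y$ for jets in the coordinates $y$. By the chain rule, for every map
$f$,
\[
 \jet\big(y_1^{j+2q}f\big)=T(y)\jet_yf .
\]
Here $T$ is a polynomial matrix, invertible for $y_1\ne0$ and zero for
$y_1=0$. We have $x_{i(a)}^jb_a=y_1^{j+2q}f_a(y)$ with monomial maps $f_a$,
and these have two properties.
\begin{itemize}
\item The $f_a$ with $i(a)=1$ include all monomial maps of degree at most
 $q$. So $c\mapsto\sum c_a\jet_yf_a(y)$ is onto $\C^R$ for every $y$.
\item If $i(a)=i>1$, then $f_a$ is divisible by $y_i^{j+q}$. So for all $a$
 we have $\jet_yf_a=(x_{i(a)}/x_1)^j\hat\tau_a$ with $\hat\tau_a$
 polynomial in $y$, and $\tau_a=y_1^{-j}T\hat\tau_a$.
\end{itemize}
Let $\hat C$ be the closure of the set of pairs $(y,\omega)$ with
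$y_1\ne0$ and $(x(y),T(y)\omega)\in C$. It is analytic near $\{y_1=0\}$,
and $\hat C\cap\{y_1=0\}$ has dimension at most $R-1$. By the first
property, the pairs $(y,c)$ with $y_1=0$ and
$(y,\sum c_a\jet_yf_a(y))\in\hat C$ form an analytic set of dimension at
most $N-1$. Hence a generic $c$ belongs to no such pair.

Suppose that \eqref{eq:nondeg} fails. Then there is an arc in $C'$ through
the origin on which $x\not\equiv0$ and $\ord(w-\lambda)>j\ord x$. We may
assume that it lifts to our chart. By the second property, along this arc
$\sum w_a\tau_a=T\omega$, where
\[
 \omega=\sum c_a\jet_yf_a+\sum y_1^{-j}(w_a-\lambda_a)\hat\tau_a .
\]
The second sum tends to zero. So the limit of $y$ and the vector $c$ form
one of the excluded pairs, a contradiction.
\end{proof}

\subsection{Euler integrals}\label{subsec:euler}

Give each coordinate of $u$ the weight $3q$, and let $A,B\ge1$. A
polynomial $G$ on $J$ has \emph{type} $(A,B)$ if it involves no derivatives
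of order $q$, has degree at most $A$ in $(x_1,\dots,x_n,u)$, and has degree
at most $B$ in $(\e,u)$.

Let $\alpha$ be an algebraically constructible function on $\C^\nu$. Given
$j$, choose a generic $c$, and then a generic polynomial map
$v\colon\C^\nu\to\C^r$ of degree at most $q$. Put
\[
 g_\eta(x)=G\big(x,\jet(h_c+\eta v)(x)\big),\qquad
 I(\alpha,G)=\int_{|x|\le\rho}\alpha\,\one_{\{g_\eta\ne0\}}\,d\chi ,
\]
where $0<|\eta|\ll\rho\ll1$. This is the integral over the Milnor fiber of
$\eta$ at the origin, that is, the value there of the nearby cycle
function \cite[Chapter~4]{Dim}.

Write $\CC(\alpha)=\sum m_\Lambda[\Lambda]$ for the characteristic cycle of
$\alpha$. We normalize it so that $\CC(\one_Z)$ is $(-1)^{\dim Z}$ times
the conormal bundle when $Z$ is smooth and closed. Let $\deg\Lambda$ be the
degree of the closure of $\Lambda\subset T^*\C^\nu=X\times\C\times\C^\nu$
in the Segre embedding of $\P^n\times\P^1\times\P^\nu$. Put
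$\|\alpha\|=\sum|m_\Lambda|\deg\Lambda$.

\begin{Prop}\label{prop:euler}
Suppose that the support of $\alpha$ projects to a subset of $X$ of
dimension at most $\kappa$, and that $G$ has type $(A,B)$. Then for every
$j$, the integer $I(\alpha,G)$ is congruent modulo $j$ to an integer of
absolute value at most $K(\alpha)A^\kappa B$. The constant $K(\alpha)$
depends only on $\alpha$, and $K(\one)\le(\nu+1)3^\nu$.
\end{Prop}
\begin{proof}
Choose generic linear forms $\ell_1,\dots,\ell_\nu$ one after another, and
put $\alpha_i=\alpha\one_{\{\ell_1=\dots=\ell_i=0\}}$. The numbers
$\|\alpha_i\|$ vary constructibly with the forms, so their generic values
depend only on $\alpha$. Let $K(\alpha)=\sum_{i=0}^\nu\|\alpha_i\|$.

Apply Lemma~\ref{lem:polar} of the Appendix to each component of
$\CC(\alpha_i)$. By linearity,
\[
 I(\alpha_i,G)-I(\alpha_{i+1},G)
 =\sum_\Lambda m_\Lambda\,(C_\Lambda\cdot\jet h_c)_0
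\]
for cycles $C_\Lambda$ with $e_j(C_\Lambda)\le A^\kappa B\deg\Lambda$. By
Lemma~\ref{lem:congruence}, this difference is congruent to an integer of
absolute value at most $\|\alpha_i\|A^\kappa B$. Also
$|I(\alpha_\nu,G)|\le|\alpha(0)|=\|\alpha_\nu\|$. Summing over $i$ gives
the claim.

If $\alpha=\one$, each $\CC(\alpha_i)$ is, up to sign, a linear space of
dimension $\nu$. Hyperplanes of the Segre embedding restrict to cubics on
it, so $\|\alpha_i\|\le3^\nu$.
\end{proof}

\section{Intersection multiplicities}

We first estimate the multiplicity of a perturbed, isolated zero modulo
$j$. We then deduce the main theorem, and finally show that it is sharp.

\subsection{Isolated intersection multiplicities}

Let $\Delta\ge\delta$ and $D\ge3q$ be integers. Let
$\Phi\colon\C^\nu\to\C^r$ be a polynomial map with $\Phi(0)=0$, of degree
at most $\Delta$ in $x_1,\dots,x_n$ and at most $D$ in $\e$. Writing $u_0$
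for the component of order zero of $u$, consider the smooth analytic cycle
\[
 C_\Phi=\{(x,u)\in J:\ x\in\tL,\ \Phi(x)+u_0=0\}.
\]
For generic $c$, Lemma~\ref{lem:congruence} shows that
\[
 \mu_j:=\mult_0(\Phi+h_c)|_{\tL}=(C_\Phi\cdot\jet h_c)_0
\]
is finite. Put $d_0=(\nu+1)Q^r$.

\begin{Prop}\label{prop:isolated}
For every $j$, the number $\mu_j$ is congruent modulo $j$ to an integer of
absolute value at most $K'\Delta^\kappa D$. Here one may take
\begin{enumerate}
\item $\kappa=n$ and $K'=(120\,qd_0)^\nu$, if $W=X$ or $W$ is cut out by
 polynomials of degree at most $\Delta$;
\item $\kappa=\dim W$ and $K'$ depending only on $W$, $p$ and $k$, in
 general.
\end{enumerate}
\end{Prop}
\begin{proof}
\emph{Multiplicity as an Euler integral.} This step follows \cite{GK}. For
$x\in\tW$, let $\beta(x,\eta)$ be the multiplicity at $x$ of
$\Phi+h_c+\eta v$ on the leaf through $x$. For $x\notin\tW$ put
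$\beta(x,\eta)=0$. Near the origin $\tW=\tL\times S$. Since $\mu_j$ is
finite, the projection $\pi$ to $S\times\C_\eta$ is finite on the support
of $\beta$, and conservation of number gives
$\pi_*\beta=\mu_j\one_{S\times\C}$. Nearby cycles commute with proper
direct images \cite[\S4.2]{Dim}, and a small closed ball in $S$ is
contractible. Hence
\begin{equation}\label{eq:GK}
 \mu_j=\int_{|x|\le\rho}\beta(x,\eta)\,d\chi,\qquad 0<|\eta|\ll\rho\ll1 .
\end{equation}

\emph{Equations for the multiplicity.} Let $\cE$ be the space of $Q$-jets
at $0$ of maps $f\colon\C^r\to\C^r$. By the Nakayama lemma,
$\mult_0f\ge m$ if and only if $\dim\cO/(\langle f\rangle+\fm^m)\ge m$. For
$m\le Q+1$ this condition defines a cone $\Sigma_m\subset\cE$. It is cut
out by minors of size at most $m^r$ of a matrix that is linear in $f$.

The jets $(P(t_1),\dots,P(t_r))$, with $P$ a polynomial in one variable of
degree at most $\nu$, form a subspace of dimension $\nu+1$. Its nonzero
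elements have multiplicity at most $\nu^r=Q$, so it meets $\Sigma_{Q+1}$
only at $0$. Thus $\Sigma_{Q+1}$ has codimension greater than $\nu$.

For $m\le Q$, let $G_{m,0},\dots,G_{m,\nu}$ be generic linear combinations
of the minors defining $\Sigma_m$. Their common zeros outside $\Sigma_m$
have codimension greater than $\nu$. Therefore, off an algebraic set
$\Sigma\subset\cE$ of codimension greater than $\nu$,
\begin{equation}\label{eq:mult}
 \mult_0=\sum_{m=1}^Q\prod_{i=0}^{\nu}\big(1-\one_{\{G_{m,i}\ne0\}}\big).
\end{equation}
On expansion this is a sum of $Q2^{\nu+1}$ functions
$\pm\one_{\{G\ne0\}}$, where $\deg G\le d_0$.

\emph{Passing to $J$.} Define $\cV\colon J\to\cE$ by
\[
 \cV\big(x,\jet h(x)\big)=
 \big(V_1^{\gamma_1}\cdots V_r^{\gamma_r}(\Phi+h)(x)\big)_{|\gamma|\le Q}.
\]
For $x\in\tW$ this is the jet of $\Phi+h$ along the leaf. The components of
$\cV$ have type $(4q\Delta,D)$. Where the $V_i$ are independent, $\cV$ is a
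surjective affine function of $u$, so $\cV^{-1}(\Sigma)$ has codimension
greater than $\nu$ there. For generic $v$ and small $\eta\ne0$, the graph
of $\jet(h_c+\eta v)$ therefore avoids this set near $x=0$. By
\eqref{eq:GK} and \eqref{eq:mult}, $\mu_j$ is a sum of $Q2^{\nu+1}$ terms
$\pm I(\one_{\tW},G)$, with $G$ of type $(4qd_0\Delta,d_0D)$. Now (2)
follows from Proposition~\ref{prop:euler}.

In case (1), $W$ is the zero set of $\nu$ generic linear combinations $E_i$
of its equations. Thus
$\one_{\tW}=\prod_{i=1}^\nu(1-\one_{\{E_i\ne0\}})$. Expanding again, we
write $\mu_j$ as a sum of $Q2^{2\nu+1}$ terms $\pm I(\one,G)$, with $G$ of
type $(5qd_0\Delta,d_0D)$. Proposition~\ref{prop:euler} gives the constant
\[
 Q2^{2\nu+1}(\nu+1)3^\nu(5qd_0)^nd_0\le(120\,qd_0)^\nu .\qedhere
\]
\end{proof}

\subsection{Non-isolated intersection multiplicities}

We make no assumption on the zero set of $\Phi$ in $\tL$. For generic $c$,
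let $e^*(\Phi)$ be the number of solutions of $\Phi+\eta b_c=0$ on $\tL$
that tend to the origin with $\eta$, counted with multiplicities.

\begin{Prop}\label{prop:estar}
With $\kappa$ and $K'$ as above, $e^*(\Phi)\le K'\Delta^\kappa D$.
\end{Prop}
\begin{proof}
The cycle $C_\Phi$ involves only $x$ and $u_0$, and the component of order
zero of $\tau_c$ is $b_c$. Hence $e_j(C_\Phi)=e^*(\Phi)$ for all $j$, and
this number is finite. Choose $j>e^*(\Phi)+K'\Delta^\kappa D$.
Lemma~\ref{lem:congruence} gives $\mu_j\equiv e^*(\Phi)\pmod j$. By
Proposition~\ref{prop:isolated}, $e^*(\Phi)$ is then congruent to an
integer of absolute value at most $K'\Delta^\kappa D$. These two integers
differ by less than $j$, so they are equal.
\end{proof}

\begin{Thm}\label{thm:main}
Let $\Delta\ge\max(d_1,\dots,d_k,\delta)$ be an integer.
\begin{enumerate}
\item If $W=X$, or if $W$ is cut out by polynomials of degree at most
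 $\Delta$, then
 \[
  \cN(d_1,\dots,d_k)\le(n+1)^{(k+4)^2(n+1)}\,d_1\cdots d_k\,\Delta^{n-k}.
 \]
\item For every $W$ there is a constant $K$, depending only on $W$, $p$ and
 $k$, such that
 \[
  \cN(d_1,\dots,d_k)\le K\,d_1\cdots d_k\,\Delta^{\dim W-k}.
 \]
\end{enumerate}
\end{Thm}
\begin{proof}
We first show that $\cN(\Delta,\dots,\Delta)\le K'\Delta^\kappa$. Let $M$
be an integer with $1\le M\le\cN(\Delta,\dots,\Delta)$. In every
neighborhood of $p$, some system $F$ of degree at most $\Delta$ has at
least $M$ isolated solutions, counted with multiplicities. By changing the
constant terms we make these solutions simple. By rescaling we make the
coefficients of $F$ arbitrarily small.

The tuples $(F,t^1,\dots,t^M)$, where the $t^l\in\cL$ are distinct simple
solutions of $F=0$, form a difference of two analytic sets. We have just
seen that its closure contains $(0,p,\dots,p)$. So there is a holomorphic
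arc $(F^\e,t^1(\e),\dots,t^M(\e))$ through this point that lies in the set
for $\e\ne0$. Let $L_0$ bound the orders in $\e$ of the differences
$t^l-t^{l'}$ and of the Jacobians $\det\partial_tF^\e(t^l(\e))$. Put
$L=L_0+2qk$, and take any $D>2L$.

Let $\bar F$ be the truncation of $F^\e$ modulo $\e^D$, and put
\[
 \Phi=(\bar F_1,\dots,\bar F_k,\e^D).
\]
Write $b_c=(b^1,\dots,b^r)$, with $c$ generic. All monomials of $b^r$ have
degree at least $2q$, and $\e^{2q}$ is one of them. So $b^r$ has order
exactly $2q$ along each arc $(t^l(\e),\e)$. Consider on $\tL$ the system
\begin{equation}\label{eq:hensel}
 b^r\bar F_i-\e^Db^i=0,\qquad i=1,\dots,k .
\end{equation}
It is congruent to $b^rF^\e=0$ modulo $\e^D$. Along $t^l(\e)$ its left side
is therefore $O(\e^D)$, and its Jacobian in $t$ has order at most $L$. By
Hensel's lemma, \eqref{eq:hensel} has a holomorphic solution
$\tilde t^l(\e)\equiv t^l(\e)\pmod{\e^{D-L}}$. Since $D-L>L$, these $M$
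arcs are distinct, and $b^r$ still has order $2q$ along them.

On each new arc we have $\Phi+\eta b_c=0$ with $\eta=-\e^D/b^r$, and this
function of $\e$ has order $D-2q$. So each arc supplies $D-2q$ solutions
for every small $\eta\neq0$. By Proposition~\ref{prop:estar},
\[
 (D-2q)M\le e^*(\Phi)\le K'\Delta^\kappa D .
\]
Letting $D\to\infty$ gives $M\le K'\Delta^\kappa$, as claimed.

Now let $\deg F_i\le d_i$, and put
$a_i=\lfloor\Delta/d_i\rfloor\ge\Delta/(2d_i)$. The system
$F_1^{a_1}=\dots=F_k^{a_k}=0$ has degree at most $\Delta$. It has the same
isolated solutions, with multiplicities multiplied by $a_1\cdots a_k$.
Hence
\[
 \cN(d_1,\dots,d_k)\le2^kK'\,d_1\cdots d_k\,\Delta^{\kappa-k}.
\]
This proves (2). In case (1), use $q\le2\nu^r$, $d_0\le2\nu^{r^2+1}$ and
$\nu\ge2$ to get
\[
 2^kK'\le\big(960\,\nu^{r^2+r+1}\big)^\nu\le\nu^{(r^2+r+11)\nu}
 \le\nu^{(k+4)^2\nu}.\qedhere
\]
\end{proof}

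By Section~\ref{sec:setup}, part (1) applies to every Noetherian chain once
$\Delta\ge(2\delta(n+2))^{2n+1}$. So the Gabrielov--Khovanskii conjecture
holds with a bound that is polynomial in the degrees and singly exponential
in the dimensions. The deformation multiplicity of \cite{BN2} counts
isolated solutions of systems $F_1=\dots=F_{k-1}=F_k-\e=0$, so it is
covered as well. The main theorem of \cite{BN1} takes the following form.

\begin{Cor}\label{cor:BN}
Let $k=2$ and $W=X$, and let $F_1,F_2$ be polynomials of positive degrees
$d_1,d_2$ that do not vanish identically on $\cL$. Write
$F_i|_\cL=f_ig_i$, where $g_i$ collects, with their multiplicities, the
irreducible factors at $p$ that divide both restrictions. Then
\[
 \mult_p\langle f_1,f_2\rangle\le
 (n+1)^{36(n+1)}\,d_1d_2\max(d_1,d_2,\delta)^{n-2}.
\]
\end{Cor}
\begin{proof}
We may assume $f_1(p)=f_2(p)=0$. The germs $f_1$ and $F_2|_\cL$ are
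coprime, and
$\mult_p\langle f_1,f_2\rangle\le\mult_p\langle f_1,F_2|_\cL\rangle$. The
right side counts the solutions of $f_1=F_2-\e=0$ that tend to $p$. At
these points $F_2\ne0$, hence $g_1\ne0$. So they are isolated solutions of
$F_1=F_2-\e=0$, with the same multiplicities.
\end{proof}

\subsection{Lower bounds}

\begin{Prop}\label{prop:lower}
\begin{enumerate}
\item For all $n,k,\delta,d_1,\dots,d_k$ there are commuting fields of
 degree at most $\delta$, and polynomials of degrees at most $d_i$, with an
 isolated common zero on $\cL$ of multiplicity at least
 \[
  d_1\cdots d_k\max(d_1,\dots,d_k,\delta)^{n-k}/(n-k+1)! .
 \]
\item For every leaf whose Zariski closure has dimension $\kappa$,
 \[
  \cN(d,\dots,d)\ge\binom{d+\kappa}{\kappa}-k .
 \]
\end{enumerate}
\end{Prop}
\begin{proof}
(1) Assume that $d_1$ is the largest of the $d_i$, and put $m=n-k+1$. Take
for $\cL$ the product of a trajectory in $\C^m$ with $\C^{k-1}$. For
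$i\ge2$, let $F_i$ be the $d_i$-th power of the $(i-1)$-st coordinate of
$\C^{k-1}$. If $\delta\ge d_1$, use the trajectory through $0$ of
$\dot x_1=1$, $\dot x_{i+1}=x_i^\delta$. Then $F_1=x_m^{d_1}$ has finite
order at least $d_1\delta^{m-1}$. If $\delta<d_1$, use the Zariski dense
trajectory $x_i=e^{\lambda_it}-1$, with rationally independent $\lambda_i$.
By linear algebra, some $F_1\ne0$ of degree at most $d_1$ has finite order
at least $\binom{d_1+m}m-1\ge d_1^m/m!$.

(2) The restrictions to $\cL$ of polynomials of degree at most $d$ form a
space of dimension $m\ge\binom{d+\kappa}\kappa$. Choose $m-k$ generic
points in a connected neighborhood of $p$. The values at these points,
together with the $k$ first derivatives at any one of them, form a basis of
the dual space. So the functions vanishing at all the points form a space
of dimension $k$, and each point is a simple common zero of a basis of this
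space.
\end{proof}

Thus Theorem~\ref{thm:main}(1) for $W=X$ and Corollary~\ref{cor:BN} are
optimal up to factors depending on the dimensions. Taking for $W$ the
Zariski closure of $\cL$ in Theorem~\ref{thm:main}(2), we find that
$\cN(d,\dots,d)\asymp d^\kappa$ as $d\to\infty$, for every Noetherian
chain.

\section{Appendix}

Here we prove the lemma used in subsection~\ref{subsec:euler}. Part (a) is
a form of L\^e's attaching formula \cite{Le}. What we need in addition is
that the polar variety comes from a cycle in $J$ that does not depend on
$j$. We use two known results on characteristic cycles.

\emph{The index formula} \cite[\S4.3]{Dim}. Let $x$ be an isolated critical
point of a holomorphic function $\ell$, with respect to a Whitney
stratification adapted to a constructible function $\beta$. Then
$\beta(x)$, minus the integral of $\beta$ over the Milnor fiber of $\ell$
at $x$, equals the intersection number $(\CC(\beta)\cdot d\ell)_x$.

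\emph{Ginsburg's formula} \cite[Theorem~3.2]{Gin}. If
$\CC(\alpha)=[\Lambda]$ and $g$ is a polynomial, then
\[
 \CC\big(\alpha\one_{\{g\ne0\}}\big)
 =\lim_{s\to0}\big(\Lambda|_{g\ne0}+s\,d\log g\big).
\]
For $s\neq0$ the variety on the right is closed in $T^*\C^\nu$. Indeed, the
Liouville form restricts on it to $s\,d\log g$, which would have a pole on
any arc tending to $\{g=0\}$.

\begin{Lem}\label{lem:polar}
Let $\CC(\alpha)=[\Lambda]$, where $\Lambda$ is irreducible and projects to
a subset of $X$ of dimension at most $\kappa$. Let $G$ have type $(A,B)$.
For a generic linear form $\ell$ there is a cycle $C$ in $J$ such that, for
every $j$:
\begin{enumerate}
\item[(a)] $I(\alpha,G)-I(\alpha\one_{\{\ell=0\}},G)=(C\cdot\jet h_c)_0$
 for generic $c$ and $v$;
\item[(b)] $e_j(C)\le A^\kappa B\deg\Lambda$.
\end{enumerate}
\end{Lem}
\begin{proof}
\emph{Construction of $C$.} Let $\nabla G$ be the total differential of
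$G$. This is the vector of polynomials on $J$ such that
$\nabla G(x,\jet h)$ is the differential of $x\mapsto G(x,\jet h(x))$ for
every $h$. It satisfies the same degree bounds as $G$. On $\{G\ne0\}$
define
\[
 \theta_s(x,u)=\big(x,\ d\ell-s\,\nabla G/G\big)\in T^*\C^\nu .
\]
Since $\Lambda$ is conic, $\theta_s^{-1}(\Lambda)$ depends only on
$\ell/s$. The map $(x,u,\ell)\mapsto\theta_1(x,u)$ is a submersion. So for
generic $\ell$, the set $\theta_s^{-1}(\Lambda)$ has pure codimension $\nu$
for all $s$ outside a finite set. Let $\cC$ be the closure in
$J\times\C_s$ of the family of cycles $\theta_s^*[\Lambda]$ over the
remaining $s$, and let $C_s$ be its fibers. Let $C$ be $C_0$ with the
component $\{x=0\}$ deleted, if it is present.

Call a polynomial section \emph{good} if its graph meets $C_0$ in a finite
set and misses $C_s\cap\{G=0\}$ for all small $s\ne0$. Both $C_0$ and
$\cC\cap\{G=0\}$ have dimension at most $R$. So any polynomial section
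becomes good after we add to it a generic constant, or the jet of a generic
map of degree at most $q$. For a good $\sigma$ and small $s\neq0$, the
intersections of $C_s$ with $\sigma$ correspond, with multiplicities, to
the solutions $(x,\xi)\in\Lambda$ of
\begin{equation}\label{eq:polar}
 G(x,\sigma(x))\,(\xi-d\ell)+s\,\nabla G(x,\sigma(x))=0
\end{equation}
at which $G(x,\sigma(x))\ne0$.

\emph{Proof of (b).} Fix a small $\eta\ne0$, and add a very small generic
constant to $\eta\tau_c$. This gives a good section $\sigma$ of degree at
most $3q$. By conservation of number, $e_j(C)$ is at most the total
multiplicity of the isolated solutions of \eqref{eq:polar} on $\Lambda$,
for small $s\ne0$. These are $\nu$ equations of multidegree at most
$(A,B,1)$ on $\P^n\times\P^1\times\P^\nu$. Let $H_1,H_2,H_3$ be the
hyperplane classes of the three factors. The Bezout inequality
\cite[\S12.2]{Ful} gives
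\[
 e_j(C)\le\int_{\overline\Lambda}(AH_1+BH_2+H_3)^\nu .
\]
On $\overline\Lambda$ we have $H_1^{\kappa+1}=0$ and $H_2^2=0$, and all
monomials in the $H_i$ have nonnegative degree. So the integral is at most
$A^\kappa B\deg\Lambda$.

\emph{Proof of (a).} Fix a Whitney stratification of $J$ adapted to
$\alpha$, to $\{G=0\}$ and to $\{x=0\}$. For generic $\ell$, the hyperplane
$\{\ell=0\}$ is transversal to the strata over $x\ne0$. Over $x\ne0$, the
vector $\jet(h_c+v)(x)$ depends submersively on $c$, and also on $v$. Take
$c$ and $v$ generic. Then for all small $\eta$, including $\eta=0$, the
section $\sigma_\eta=\jet(h_c+\eta v)$ is transversal over $x\ne0$ to the
strata and to their intersections with $\{\ell=0\}$. The preimages of the
strata therefore form a Whitney stratification of $\C^\nu$ adapted to
$\beta_\eta=\alpha\one_{\{g_\eta\ne0\}}$. The origin is a stratum, and it
is the only critical point of $\ell$ on $\{\ell=0\}$. For $\eta=0$ it is
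therefore an isolated critical point.

Let $\Omega=\{|x|\le\rho,\ |\ell|\le\rho'\}$ with $\rho'\ll\rho\ll1$. For
$\eta=0$, the origin is the only critical point in $\Omega$, and the fibers
of $\ell$ in $\Omega$ are transversal to the strata of the sphere
$|x|=\rho$. For $|\eta|\ll\rho'$ this transversality persists, and the
critical set stays away from $\partial\Omega$. The critical set in $\Omega$
is then compact and analytic, hence finite. Moreover
$I(\alpha,G)=\int_\Omega\beta_\eta\,d\chi$ for small $\eta\ne0$. Indeed,
for $\eta=0$ the integrals over $\Omega$ and over the ball both equal
$\beta_0(0)$. By Thom's isotopy lemma, the integral over the difference of
these two sets does not depend on small $\eta$.

Fix a small $\eta\neq0$, and consider the function
$t\mapsto\int_{\Omega\cap\{\ell=t\}}\beta_\eta\,d\chi$ on the disc
$|t|\le\rho'$. By the isotopy lemma it equals a constant $\chi_0$ off the
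critical values. By the index formula, at a critical value it equals
$\chi_0$ plus the sum of $(\CC(\beta_\eta)\cdot d\ell)_x$ over the critical
points $x$ of that fiber. Its integral over the disc is $I(\alpha,G)$, and
its value at $t=0$ is $I(\alpha\one_{\{\ell=0\}},G)$. Subtracting, we get
\begin{equation}\label{eq:attach}
 I(\alpha,G)-I(\alpha\one_{\{\ell=0\}},G)
 =\sum_{x\in\Omega\setminus\{0\}}\big(\CC(\beta_\eta)\cdot d\ell\big)_x .
\end{equation}

The section $\sigma_\eta$ is good, and for it \eqref{eq:polar} reads
$\xi+s\,d\log g_\eta=d\ell$. By Ginsburg's formula and conservation of
number,
\[
 \big(\CC(\beta_\eta)\cdot d\ell\big)_x=(C_0\cdot\sigma_\eta)_x ,
\]
since both sides count the solutions of \eqref{eq:polar} that tend to a
point over $x$ as $s\to0$. For $x\ne0$ we may replace $C_0$ by $C$. The
cycle $C$ does not contain the fiber $\{x=0\}$, so for generic $v$ it does
not meet $\sigma_\eta$ over the origin. Thus the right side of
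\eqref{eq:attach} is the total intersection number of $C$ with
$\sigma_\eta$ over $\Omega$. By Lemma~\ref{lem:congruence}, for small
$\rho$ the section $\sigma_0=\jet h_c$ meets $C$ over $\Omega$ at most at
the origin. The total intersection number is therefore
$(C\cdot\jet h_c)_0$, which proves (a).
\end{proof}

\end{document}
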